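\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,amsmath,enumerate,xcolor,hyperref}

\DeclareMathOperator{\FS}{\mathsf{FS}}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dfn}[1]{\textcolor{blue}{\emph{#1}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Frozen friends and strangers]{Frozen friends and strangers and the Bollob\'as--Eldridge--Catlin conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n$-vertex graphs $X$ and $Y$, an isolated vertex of the friends-and-strangers graph $\FS(X,Y)$ is the same thing as a packing of $X$ and $Y$. A conjecture of Bollob\'as, Eldridge, and Catlin from the 1970s predicts that one exists whenever $(\Delta(X)+1)(\Delta(Y)+1)\leq n+1$. We prove this conjecture for every fixed value of $\Delta(X)$ and all sufficiently large $n$. We also prove it asymptotically for arbitrary degrees: the condition $(\Delta(X)+1)(\Delta(Y)+1)\leq(1-o(1))n$ suffices. When $X$ has bounded degree and is far from a disjoint union of cliques on $\Delta(X)+1$ vertices, we show that the conjectured condition can even be relaxed. These results give necessary conditions for $\FS(X,Y)$ to be connected. The main tool is a random greedy embedding whose weights are chosen by Brouwer's fixed point theorem.
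\end{abstract}

\maketitle

\section{Introduction}\label{Sec:Intro}

Put one person on each vertex of an $n$-vertex graph $X$, and let a second graph $Y$, whose vertices are the people, record who is friends with whom. Friends at the two ends of an edge of $X$ are allowed to trade places. The worst thing that can happen in this game is that nobody can move at all. We ask how sparse $X$ and $Y$ must be to guarantee that such a frozen configuration exists.

Defant and Kravitz \cite{DK} encoded the game in the \dfn{friends-and-strangers graph} $\FS(X,Y)$. Its vertices are the bijections $\sigma\colon V(X)\to V(Y)$, and $\sigma$ is adjacent to $\sigma\circ(x\,x')$ whenever $\{x,x'\}\in E(X)$ and $\{\sigma(x),\sigma(x')\}\in E(Y)$. Thus $\sigma$ is an isolated vertex exactly when it sends no edge of $X$ to an edge of $Y$. Such a bijection is called a \dfn{packing}, and we say that $X$ and $Y$ \dfn{pack} if one exists. This relation is symmetric in $X$ and $Y$. We write $\Delta(G)$ for the maximum degree of a graph $G$.

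\begin{example}\label{Exam:Sharp}
Let $a,b\geq1$ and $n=(a+1)(b+1)-2$. Let $X$ consist of $b$ copies of $K_{a+1}$ and one copy of $K_{a-1}$, and let $Y$ consist of $a$ copies of $K_{b+1}$ and one copy of $K_{b-1}$. In a packing, each copy of $K_{a+1}$ in $X$ would need a person from each of the $a+1$ cliques of $Y$. The last clique has too few people, so $\FS(X,Y)$ has no isolated vertex.
\end{example}

The central question in \cite{DK}, which extends Wilson's work on sliding puzzles \cite{Wilson}, is when $\FS(X,Y)$ is connected. Isolated vertices are the simplest obstruction. Alon, Defant, and Kravitz \cite{ADK} pointed out their link with packings (see also \cite{Jeong}) and showed that they determine the connectivity threshold for random $X$ and $Y$ up to a factor of $n^{o(1)}$. See \cite{BCGM,Krishnan} for later work on random pairs. The corresponding extremal question is a much older problem, posed by Bollob\'as and Eldridge \cite{BE} and by Catlin \cite{Catlin}.

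\begin{conjecture}[Bollob\'as--Eldridge--Catlin]\label{Conj}
If $X$ and $Y$ are $n$-vertex graphs such that $(\Delta(X)+1)(\Delta(Y)+1)\leq n+1$, then $X$ and $Y$ pack.
\end{conjecture}

Example~\ref{Exam:Sharp} shows that $n+1$ cannot be replaced by $n+2$. The case in which $X$ is a disjoint union of equal cliques is the Hajnal--Szemer\'edi theorem \cite{HS}. Sauer and Spencer \cite{SS} proved that $X$ and $Y$ pack if $2\Delta(X)\Delta(Y)<n$. The conjecture holds when $\Delta(X)\leq2$ \cite{AB,AF}, and Csaba, Shokoufandeh, and Szemer\'edi \cite{CSS} proved it when $\Delta(X)=3$ and $n$ is large. For $X$ of bounded degree and large $n$, it is also known when $X$ is bipartite \cite{Csaba}, and it is known asymptotically when $X$ has sublinear bandwidth \cite{BST}. The best published bound for general graphs that we know of is due to Kaul, Kostochka, and Yu \cite{KKY}: if both maximum degrees are at least $300$, then $(\Delta(X)+1)(\Delta(Y)+1)\leq0.6n+1$ suffices.

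Our first theorem settles the conjecture for large graphs when one of the two degrees is fixed.

\begin{theorem}\label{Thm:Exact}
For every $\Delta\geq1$, there is an $n_0$ with the following property. If $X$ and $Y$ are graphs on $n\geq n_0$ vertices with $\Delta(X)\leq\Delta$ and $(\Delta+1)(\Delta(Y)+1)\leq n+1$, then $X$ and $Y$ pack.
\end{theorem}

Equivalently, every graph on $n\geq n_0$ vertices with minimum degree at least $(\Delta n-1)/(\Delta+1)$ contains every $n$-vertex graph of maximum degree at most $\Delta$. Our second theorem replaces the constant $0.6$ by the optimal $1-o(1)$ when both degrees are large.

\begin{theorem}\label{Thm:Large}
For every $\eps\in(0,1)$, there is an $a_0$ with the following property. If $a,b\geq a_0$ are integers with $ab\leq(1-\eps)n$, then any $n$-vertex graphs $X$ and $Y$ with $\Delta(X)\leq a$ and $\Delta(Y)\leq b$ pack.
\end{theorem}

Applying Theorem~\ref{Thm:Exact} to each $\Delta<a_0$, we obtain a statement with no restriction on the degrees.

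\begin{corollary}\label{Cor:Asymptotic}
For every $\eps>0$ and all sufficiently large $n$, any $n$-vertex graphs $X$ and $Y$ with $(\Delta(X)+1)(\Delta(Y)+1)\leq(1-\eps)n$ pack. In particular, $\FS(X,Y)$ is disconnected.
\end{corollary}

We recall that G.~Kun announced in lectures, around 2009, an asymptotic version of Conjecture~\ref{Conj} along the lines of Theorem~\ref{Thm:Large}, and later a proof for large graphs. To the best of our knowledge, no proof of either has appeared, and subsequent papers such as \cite{CK} treat the conjecture as open.

On the way to Theorem~\ref{Thm:Exact}, we show that cliques are the only reason for the conjectured threshold, in the spirit of Brooks's theorem.

\begin{theorem}\label{Thm:Brooks}
For all $r\geq3$ and $\zeta>0$, there is a $\gamma>0$ such that the following holds for all sufficiently large $n$. Let $X$ and $Y$ be $n$-vertex graphs with $\Delta(X)\leq r-1$ and $\Delta(Y)\leq(1/r+\gamma)n$. If at least $\zeta n$ vertices of $X$ lie in no copy of $K_r$, then $X$ and $Y$ pack.
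\end{theorem}

If $\FS(X,Y)$ is connected, then so is $X$. A connected graph with more than $r$ vertices and maximum degree at most $r-1$ contains no $K_r$. Hence, for fixed $r\geq 3$ and large $n$, connectedness of $\FS(X,Y)$ together with $\Delta(X)\leq r-1$ forces $\Delta(Y)>(1/r+\gamma)n$, where $\gamma=\gamma(r)>0$.

\medskip

In Section~\ref{Sec:General}, we explain how to complete a packing that misses only a few vertices. We use the switch of Sauer and Spencer \cite{SS} within the absorbing method of R\"odl, Ruci\'nski, and Szemer\'edi \cite{RRS}.

Section~\ref{Sec:Greedy} contains the main idea. Write $a=\Delta(X)$ and $b=\Delta(Y)$, and embed the vertices of $X$ greedily in a random order. As in the usual proof of the Caro--Wei bound (see \cite{AS}), we expect at least $jn/(a+1)$ vertices to have fewer than $j$ earlier neighbors, for each $j\leq a+1$. For such a vertex, the earlier neighbors rule out at most $(j-1)b$ images. So if $(a+1)b\leq n$, then every set $S\subseteq V(Y)$ is accessible to about $|S|$ vertices or more, whatever the earlier choices were. This resembles Hall's condition. We exploit it by giving the vertices of $Y$ weights that balance the demand for them. The weights come from a fixed point argument, as equilibrium prices do in economics (compare \cite{HZ}).

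We prove Theorem~\ref{Thm:Large} in Section~\ref{Sec:Large} and Theorem~\ref{Thm:Brooks} in Section~\ref{Sec:Few}. In Section~\ref{Sec:Many}, we treat graphs $X$ that consist almost entirely of cliques and finish the proof of Theorem~\ref{Thm:Exact}. Section~\ref{Sec:Conclusion} describes the part of Conjecture~\ref{Conj} that remains open and raises some further questions.

\subsection{Notation and terminology}
All graphs are simple, and logarithms are natural.
\begin{itemize}
\item We write $N(v)$ for the neighborhood of $v$ in the graph ($X$ or $Y$) that contains it. We put $N[v]=N(v)\cup\{v\}$ and $N(W)=\bigcup_{v\in W}N(v)$. The subgraph of $G$ induced on $W$ is $G\vert_W$.
\item A \dfn{partial packing} is an injection $\pi$ from a subset of $V(X)$ to $V(Y)$ that sends no edge of $X$ to an edge of $Y$.
\item The vertices in the domain of $\pi$ are \dfn{placed}, and those in its image are \dfn{used}. For any $W\subseteq V(X)$, we write $\pi(W)$ for the set of images of the placed vertices of $W$.
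\end{itemize}
The standard probabilistic inequalities that we use can be found in \cite{AS}.

\section{General Properties of Partial Packings}\label{Sec:General}

Let $\pi$ be a partial packing, let $u\in V(X)$ be unplaced, and let $v\in V(Y)$ be unused. Suppose that a placed vertex $x$ satisfies
\begin{equation}\label{Eq:Switch}
x\notin N(u),\qquad \pi(x)\notin N(\pi(N(u))),\qquad \pi(N(x))\cap N(v)=\emptyset.
\end{equation}
Then sending $u$ to $\pi(x)$ and moving $x$ to $v$ produces a partial packing with one more placed vertex. We call this operation a \dfn{switch}. A partial packing $\pi_0$ is \dfn{$\delta$-absorbing} if every partial packing that extends $\pi_0$ and has at most $\delta n$ unused vertices can be turned into a packing by switches.

\begin{lemma}\label{Lem:Absorb}
Suppose $\Delta(X)\leq a<\delta n$ and $\Delta(Y)\leq b$. A partial packing $\pi_0$ is $\delta$-absorbing if it satisfies either of the following conditions.
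\begin{enumerate}[(a)]
\item For all $W\subseteq V(X)$ and $Z\subseteq V(Y)$ with $|W|\leq b$ and $|Z|\leq a$, at least $2\delta n$ placed vertices $x$ satisfy $x\notin N(W)$ and $\pi_0(x)\notin N(Z)$.
\item There is a set of vertices of $X$, called \dfn{centers}, whose closed neighborhoods are pairwise disjoint and entirely placed, with the following property. For all $v\in V(Y)$ and $Z\subseteq V(Y)$ with $|Z|\leq a$, at least $2\delta n$ centers $x$ satisfy $\pi_0(x)\notin N(Z)$ and $\pi_0(N(x))\cap N(v)=\emptyset$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi$ be obtained from an extension of $\pi_0$ by fewer than $\delta n$ switches; in case (b), assume that only centers have been moved. Let $u$ be unplaced and $v$ unused. Apply the hypothesis with $Z=\pi(N(u))$ and, in case (a), with $W=\pi^{-1}(N(v))$. Among the resulting vertices $x$, fewer than $\delta n$ have been moved and fewer than $\delta n$ are adjacent to $u$. Any other one satisfies \eqref{Eq:Switch}, so we can perform another switch.
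\end{proof}

We will need three known results in Section~\ref{Sec:Many}. The second is Kahn's form of the Frankl--R\"odl--Pippenger theorem. The third is the standard combination of the regularity lemma, Tur\'an's theorem, and the Key Lemma of \cite{KS}.

\begin{theorem}[\cite{HS}]\label{Thm:HS}
If $\Delta(G)<q$, then $V(G)$ can be partitioned into $q$ (possibly empty) independent sets whose sizes differ by at most $1$.
\end{theorem}

\begin{theorem}[\cite{Kahn}]\label{Thm:Nibble}
For all $p\geq2$ and $\delta>0$, there is a $\theta>0$ with the following property. Suppose the edges of a $p$-uniform hypergraph have nonnegative weights such that the edges containing any given vertex have total weight $1$ and the edges containing any given pair of vertices have total weight at most $\theta$. Then some matching covers all but at most a $\delta$ fraction of the vertices.
\end{theorem}

\begin{theorem}[see \cite{KS}]\label{Thm:Embed}
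For all $p\geq2$, $\Delta\geq1$, and $\theta>0$, there is a $c>0$ such that the following holds for large $n$. Every $n$-vertex graph with at least $\bigl(1-\frac1{p-1}+\theta\bigr)\frac{n^2}2$ edges contains every $p$-colorable graph with at most $cn$ vertices and maximum degree at most $\Delta$.
\end{theorem}

\section{Greedy Placement with Weights}\label{Sec:Greedy}

Throughout this section, $\eps\in(0,1)$ is fixed, and $a$ and $b$ are integers such that
\[1\leq a\leq b,\qquad \Delta(X)\leq a,\qquad\Delta(Y)\leq b,\qquad ab\leq(1-\eps)n.\]
In particular, $a\leq\sqrt n$. Let $\pi_0$ be a partial packing with at most $\eps n/2$ placed vertices. Let $U_X$ and $U_Y$ be its sets of unplaced and unused vertices, so that $|U_X|=|U_Y|$. Fix a linear order on $U_X$. The \dfn{back-degree} of $u\in U_X$ is the number of neighbors of $u$ that are placed by $\pi_0$ or precede $u$ in this order.

Given $K>1$ and weights $w\colon U_Y\to[1,K]$, the \dfn{$w$-process} extends $\pi_0$ at random by considering the vertices of $U_X$ in order. When it is the turn of $u$ and the current partial packing is $\pi$, put
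\[F_u=N(\pi(N(u))),\qquad A_u=\{v\in U_Y\setminus F_u: v\text{ is not used by }\pi\}.\]
The vertex $u$ is sent to $v\in A_u$ with probability $w(v)/(n+w(A_u))$, where $w(A)=\sum_{v\in A}w(v)$. With the remaining probability $n/(n+w(A_u))$, it is skipped and stays unplaced. The result is always a partial packing. If $u$ has back-degree $j$, then $|F_u|\leq jb$.

The distributions for one turn that arise from two sets $A$ and $A'$ have common mass at least $(n+w(A\cap A'))/(n+\max\{w(A),w(A')\})$. Hence their total variation distance is at most
\begin{equation}\label{Eq:TV}
K|A\mathbin{\triangle}A'|/n.
\end{equation}

We need an order in which one choice cannot influence too many later ones. Call an acyclic orientation of a subgraph of $X$ \dfn{tame} if, for every $\ell\geq0$, it has at most $4n(2a)^\ell/\ell!$ directed paths with $\ell$ edges. Call an order on $U_X$ tame if directing each edge of $X\vert_{U_X}$ toward its later endpoint gives a tame orientation.

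\begin{lemma}\label{Lem:Tame}
Give the vertices of $X$ independent uniform labels in $[0,1]$, and direct each edge toward the larger label. This orientation is tame with probability at least $1/2$.
\end{lemma}

\begin{proof}
The expected number of directed paths with $\ell$ edges is at most $na^\ell/\ell!$. By Markov's inequality, the failure probability is at most $\sum_{\ell\geq0}2^{-\ell}/4=1/2$.
\end{proof}

The next lemma bounds martingale differences by a coupling; see \cite{KR} for this general method.

\begin{lemma}\label{Lem:Conc}
For every $K$, there is a $c>0$, depending only on $K$, such that the following holds for every tame order and all weights $w\colon U_Y\to[1,K]$. For $B\subseteq U_Y$, let $R_B$ be the number of vertices of $B$ that are unused at the end of the $w$-process. Then $\PP(R_B\leq\EE R_B-\theta n)\leq\exp(-c\theta^2n)$ for all $\theta>0$.
\end{lemma}

\begin{proof}
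Put $\kappa=2K$. Fix $u\in U_X$, and consider two runs that have the same history before $u$ and arbitrary outcomes at $u$. Couple each later turn optimally. Let $D$ be the set of vertices before $x$ whose outcomes differ in the two runs. The two versions of $A_x$ differ in at most $2|D|+2b|D\cap N(x)|$ elements. Since $b/n\leq1/a$, it follows from \eqref{Eq:TV} that the probability $q_x$ of a disagreement at $x>u$ satisfies
\[q_x\leq\sum_{u\leq y<x}q_ym_{yx},\qquad\text{where }m_{yx}=\frac\kappa n+\frac\kappa a\mathbf 1_{x\in N(y)}.\]
By iterating, we find that the expected total number of disagreements is at most $c_u$, where these numbers are defined by the backward recursion $c_u=1+\sum_{x>u}m_{ux}c_x$. The values of $R_B$ in the two runs differ by at most the number of disagreements. Therefore, the Doob martingale of $R_B$ changes by at most $c_u$ at the turn of $u$. By Azuma's inequality, it suffices to prove that $\sum_uc_u^2=O_K(n)$.

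Let $P_\ell(u)\leq a^\ell$ be the number of directed paths in $X\vert_{U_X}$ that start at $u$ and have $\ell$ edges. Put $p_u=\sum_{\ell\geq0}P_\ell(u)(\kappa/a)^\ell\geq1$. The Cauchy--Schwarz inequality and tameness give
\[\sum_up_u^2\leq2\sum_u\sum_{\ell\geq0}2^\ell P_\ell(u)^2\Bigl(\frac\kappa a\Bigr)^{2\ell}\leq2\sum_{\ell\geq0}\Bigl(\frac{2\kappa^2}a\Bigr)^\ell\sum_uP_\ell(u)\leq8ne^{4\kappa^2}.\]
Let $g_u=1+\frac\kappa n\sum_{x>u}c_x$. Then
\[c_u=g_u+\frac\kappa a\sum_{x>u,\ x\in N(u)}c_x\qquad\text{and}\qquad p_u=1+\frac\kappa a\sum_{x>u,\ x\in N(u)}p_x.\]
Because $g_u$ decreases along the order, backward induction yields $c_u\leq g_up_u$. If $u'$ immediately precedes $u$, then $g_{u'}=g_u+\kappa c_u/n\leq g_u(1+\kappa p_u/n)$. It follows that $g_u\leq\exp\bigl(\frac\kappa n\sum_xp_x\bigr)=O_K(1)$ for every $u$, so $\sum_uc_u^2=O_K(n)$.
\end{proof}

Given $S\subseteq U_Y$ and $\eta>0$, we call $u\in U_X$ \dfn{eligible} in a run of the process if $|S\setminus F_u|\geq\eta n$. This definition pays no attention to which vertices of $S$ have already been used. Here is our substitute for Hall's theorem.

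\begin{proposition}\label{Prop:Hall}
Let $\delta\in(0,1/2)$, put $\rho=\eps/(8\log(1/\delta))$, and let $0<\eta<\delta\rho$. There are $K$ and $n_0$, depending only on $\eps$, $\delta$, and $\eta$, such that if $n\geq n_0$ and the order on $U_X$ is tame, then at least one of the following holds.
\begin{enumerate}[(i)]
\item Some partial packing extends $\pi_0$ and has at most $\delta n$ unused vertices.
\item There are weights $w\colon U_Y\to[1,K]$ and a set $S\subseteq U_Y$ with $|S|\geq\rho n$ such that the expected number of eligible vertices in the $w$-process is less than $|S|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $M=16/(\delta\eta^2)$, $h=\lceil4/\eta\rceil$, and $K=M^{h+1}/\rho$. Let $f_v(w)$ be the probability that $v$ is unused at the end of the $w$-process. This is a continuous function of $w$. By Brouwer's theorem, the map from $[1,K]^{U_Y}$ to itself that replaces each $w(v)$ by the point of $[1,K]$ nearest to $w(v)+f_v(w)-\delta$ has a fixed point $w$. At this fixed point,
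\begin{equation}\label{Eq:Fixed}
f_v(w)\leq\delta\ \text{ if }w(v)<K,\qquad\qquad f_v(w)\geq\delta\ \text{ if }w(v)>1.
\end{equation}
If every weight is less than $K$, then the expected number of unused vertices is at most $\delta n$, and (i) holds. Assume instead that $w(v_0)=K$ for some $v_0$.

We first show that many weights are large. In any run, at most $b$ vertices are sent into $N(v_0)$, including those placed by $\pi_0$. Thus $v_0\in F_u$ for at most $ab$ vertices $u$, and there are at least $|U_X|-ab\geq\eps n/2$ turns with $v_0\notin F_u$. At each such turn, if $v_0$ is still unused, it is chosen with conditional probability at least $K/(n+w(U_Y))$. Therefore,
\[\delta\leq f_{v_0}(w)\leq\exp\left(-\frac{\eps nK}{2(n+w(U_Y))}\right).\]
This says that $n+w(U_Y)\geq4\rho Kn$. As $\rho K\geq1$, we get $w(U_Y)\geq3\rho Kn$. Hence at least $\rho n$ vertices have weight at least $\rho K=M^{h+1}$.

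Next, we find a gap in the weights. For some $\theta\in\{1,M,\ldots,M^{h-1}\}$, at most $\eta n/4$ vertices have weights in $(\theta,M\theta]$. Put
\[S=\{v:w(v)>M\theta\},\qquad S^+=\{v:w(v)>\theta\}.\]
Then $|S|\geq\rho n$. By \eqref{Eq:Fixed}, the expected number of vertices sent into $S^+$ is at most $(1-\delta)|S|+\eta n/4$.

Call $u$ \emph{rich} if $|A_u\cap S|\geq\delta\eta n/2$. This is decided before the turn of $u$. A rich vertex fails to be sent into $S^+$ with conditional probability at most
\[\frac{n+\theta n}{M\theta\cdot\delta\eta n/2}\leq\frac4{M\delta\eta}=\frac\eta4.\]
So the expected number of rich vertices is at most $(1-\delta)|S|+\eta n/2$.

Finally, there are at most $(n+1)^{\sqrt n}$ sets of the form $B=S\setminus N(Z)$ with $|Z|\leq a$. Each such set with $|B|\geq\eta n$ has $\EE R_B\geq\delta\eta n$, again by \eqref{Eq:Fixed}. If $n$ is large, then Lemma~\ref{Lem:Conc} and a union bound show that with probability at least $1-\eta/4$, all of these sets satisfy $R_B\geq\delta\eta n/2$. A vertex that is unused at the end was unused at every turn, so on this event every eligible vertex is rich. The expected number of eligible vertices is thus at most $(1-\delta)|S|+\eta n$, which is less than $|S|$ because $\eta<\delta\rho$.
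\end{proof}

\section{Large Degrees}\label{Sec:Large}

\begin{proof}[Proof of Theorem~\ref{Thm:Large}]
By symmetry, we may assume that $a\leq b$. For $\gamma>0$, put $\delta=\eps^2\gamma/8$, $\rho=\eps/(8\log(1/\delta))$, and $\eta=\delta\rho/2$. Since $1/\rho$ grows only logarithmically as $\gamma\to0$, we can fix $\gamma\leq\eps^2/12$ such that $14\sqrt\gamma<\eps\rho$. Take $a_0$ large in terms of these constants, and note that $n\geq a_0^2$ and $a\leq b\leq n/a_0$.

We begin by constructing $\pi_0$. Starting from the empty map, draw $\lceil\gamma n\rceil$ independent uniform pairs $(x,y)\in V(X)\times V(Y)$. Add each one to the map if $x$ is unplaced, $y$ is unused, and the result is a partial packing. Every added pair rules out at most $2n+ab\leq3n$ pairs. Fix $W$ and $Z$ as in Lemma~\ref{Lem:Absorb}(a). At least $\eps^2n^2$ pairs satisfy $x\notin N(W)$ and $y\notin N(Z)$, so each draw adds such a pair with conditional probability at least $\eps^2-3\gamma\geq\eps^2/2$. By the Chernoff bound, the probability that fewer than $2\delta n$ such pairs are added is at most $e^{-\delta n/2}$. The number of choices of $(W,Z)$ is at most $(ea_0)^{2n/a_0}<e^{\delta n/2}$. Hence there is a $\delta$-absorbing partial packing $\pi_0$ with at most $2\gamma n$ placed vertices.

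Now give the vertices $u$ of $X$ independent uniform labels $t_u\in[0,1]$, and order $U_X$ by label. By Chebyshev's inequality, the probability that $u$ has more than $(t_u+\sqrt\gamma)a$ neighbors with smaller labels is at most $1/(4\gamma a)$. Combining this with Lemma~\ref{Lem:Tame} and the law of large numbers, we can fix the labels so that:
\begin{itemize}
\item the order is tame;
\item at most $\sqrt\gamma n$ vertices $u$ have more than $(t_u+\sqrt\gamma)a$ neighbors with smaller labels;
\item for every $t\leq1$, at least $(t-\sqrt\gamma)n$ labels are at most $t$.
\end{itemize}
Counting edges shows that at most $2\sqrt\gamma n$ vertices have more than $\sqrt\gamma a$ neighbors placed by $\pi_0$. By considering the labels up to $t-2\sqrt\gamma$, we see that for every $t\in[0,1]$, at least $(t-7\sqrt\gamma)n$ vertices of $U_X$ have back-degree at most $ta$.

Suppose that Proposition~\ref{Prop:Hall}(ii) holds, and write $|S|=sn$. Put $t=(s-\eta)/(1-\eps)$. A vertex $u$ of back-degree at most $ta$ has $|F_u|\leq tab\leq(s-\eta)n$, so it is eligible in every run. If $t\geq1$, then all $|U_X|\geq|S|$ vertices are eligible. If $t<1$, then the number of eligible vertices is at least
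\[(t-7\sqrt\gamma)n\geq(s+\eps\rho-2\eta-7\sqrt\gamma)n>sn.\]
Both conclusions contradict (ii). Thus (i) holds, and since $\pi_0$ is $\delta$-absorbing, $X$ and $Y$ pack.
\end{proof}

\section{Graphs with Few Cliques}\label{Sec:Few}

When $\Delta(X)=r-1$ and $\Delta(Y)$ is close to $n/r$, back-degrees alone rule out Proposition~\ref{Prop:Hall}(ii) unless $|S|$ is close to a multiple of $n/r$. In those cases, we find extra eligible vertices on induced paths of $X$.

\begin{proof}[Proof of Theorem~\ref{Thm:Brooks}]
Whenever two vertices of $X$ with degree less than $r-1$ are at distance at least $3$, join them by an edge. This creates no triangle and hence no new $K_r$, and it suffices to pack the larger graph. So we may assume that all but at most $r^2$ vertices of $X$ have degree $r-1$.

The constants $c$ and $L$ below depend only on $r$ and $\zeta$. We take $\gamma$ sufficiently small in terms of $r$, $\zeta$, $c$, and $L$, and then take $n$ large. Put
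\[a=r-1,\qquad b=\lfloor(1/r+\gamma)n\rfloor,\qquad\beta=b/n,\qquad\eps=1/(2r),\qquad\xi=4r^2\gamma.\]
Then $ab\leq(1-\eps)n$ and $1/r\leq\beta\leq1/r+\gamma$.

\medskip\noindent\emph{Step 1: The absorber.}
Choose $\lceil\gamma n\rceil$ centers that lie in no $K_r$ and are pairwise at distance at least $4$. For each center $x$, list $N[x]$ with $x$ first and so that every vertex has at most $r-2$ neighbors earlier in the list. This is automatic if $x$ has degree less than $r-1$; otherwise, put two nonadjacent neighbors of $x$ last. Go through these lists, sending each vertex to a uniformly random image among those that keep the map a partial packing. At most $2r\gamma n\leq\eps n/2$ vertices are placed.

Fix $v$ and $Z$ as in Lemma~\ref{Lem:Absorb}(b). We would like the image of a center to avoid $N(Z)$ and the images of its neighbors to avoid $N(v)$. Including the constraints from earlier vertices, each image has to avoid at most $r-1$ neighborhoods, so at least $\eps n/2$ unused vertices are suitable. Each center therefore succeeds with conditional probability at least $(\eps/2)^r$. There are only polynomially many pairs $(v,Z)$. By the Chernoff bound, we obtain a $\delta$-absorbing partial packing $\pi_0$ with $\delta=\gamma(\eps/2)^r/4$.

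\medskip\noindent\emph{Step 2: The order.}
Orient $X$ at random as in Lemma~\ref{Lem:Tame}. The in-degree of a vertex of degree $d$ is uniform on $\{0,\ldots,d\}$, so it is less than $j$ with probability at least $j/r$ for each $j\leq r$.

At least $\zeta n-r^2$ vertices $x$ have degree $r-1$ and two nonadjacent neighbors. For each of them, fix such neighbors $x'$ and $x''$. We say that the triple $(x',x,x'')$ has
\begin{itemize}
\item \dfn{type $1$} if $x'$ has in-degree $0$, the only in-neighbor of $x$ is $x'$, and the only in-neighbor of $x''$ is $x$;
\item \dfn{type $j$}, for $2\leq j\leq r-1$, if $x'$ and $x''$ have in-degree $0$ and $x$ has in-degree $j$.
\end{itemize}
Each type is realized by some ordering of the at most $r^2$ vertices within distance $2$ of $x$, so it occurs with probability at least $1/(r^2)!$. Changing one label affects only boundedly many in-degrees and types. By the bounded differences inequality and Lemma~\ref{Lem:Tame}, there is a tame orientation in which at least $jn/r-o(n)$ vertices have in-degree less than $j$, for each $j\leq r$, and in which each type occurs at least $\zeta n/(2(r^2)!)$ times. Each triple meets boundedly many others. So for some $c>0$, we can select at least $2cn$ triples of each type, all pairwise disjoint.

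At most $\xi n/2$ vertices are placed by $\pi_0$ or adjacent to a placed vertex. Discard the selected triples that contain such a vertex; at least $cn$ of each type remain. Order $U_X$ by label. For each $j\leq r$,
\begin{equation}\label{Eq:Back}
\text{at least }(j/r-\xi)n\text{ vertices of }U_X\text{ have back-degree less than }j.
\end{equation}

Call the vertices of back-degree $0$ \dfn{sources}. We may move the sources to the front and rearrange them arbitrarily without changing the orientation of $X\vert_{U_X}$ or any back-degree. Arrange them in consecutive groups of size at most $L=2/c+3$ so that:
\begin{itemize}
\item the first vertices of the groups are the vertices $x'$ of the remaining triples of type $1$;
\item in each remaining triple of any other type, $x''$ immediately follows $x'$.
\end{itemize}

\medskip\noindent\emph{Step 3: Counting eligible vertices.}
Apply Proposition~\ref{Prop:Hall} with $\eta=\delta\rho/2<\gamma$. It suffices to rule out (ii), so suppose that (ii) holds with $|S|=sn$. Let $j\geq1$ be the integer with $(j-1)\beta\leq s-\eta<j\beta$. Every vertex of back-degree less than $j$ is always eligible. Since $|U_X|\geq|S|$, we must have $j\leq r-1$. Using \eqref{Eq:Back}, we find that
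\begin{equation}\label{Eq:Size}
j/r-\xi<s<j\beta+\eta\leq j/r+\xi
\end{equation}
and that
\begin{equation}\label{Eq:Extra}
\text{the expected number of eligible vertices of back-degree }j\text{ is at most }2\xi n.
\end{equation}

First, suppose that $j\geq2$. Consider a remaining triple $(x',x,x'')$ of type $j$, and condition on the history before $x'$. For a source $u$, the set $A_u$ is just the set of unused vertices. By \eqref{Eq:TV}, the joint distribution of the outcomes at $x'$ and $x''$ is within $K/n$ of that of two independent samples $y',y''$ from a single distribution. We regard the outcome ``skipped'' as having an empty neighborhood. For $z\in V(Y)$, put $p_z=\PP(z\in N(y'))$, and let $D=\sum_zp_z\leq b$. Then
\[\EE|N(y')\cup N(y'')|=\sum_z(2p_z-p_z^2)\leq2D-D^2/n\leq2b-\beta^2n.\]
The variable $2b-|N(y')\cup N(y'')|$ lies in $[0,2\beta n]$, so it is at least $\beta^2n/2$ with probability at least $\beta/4$. Consequently, $|F_x|\leq(j\beta-\beta^2/2)n$ with probability at least $1/(5r)$. In that case, \eqref{Eq:Size} gives $|S\setminus F_x|\geq(\beta^2/2-2\xi)n\geq\eta n$, so $x$ is eligible. Summing over the triples contradicts \eqref{Eq:Extra}, because $c/(5r)>2\xi$.

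Next, suppose that $j=1$. Let $T=\{v\in V(Y):|S\setminus N(v)|<\eta n\}$. Counting adjacent pairs in $T\times S$ gives $|T|(s-\eta)\leq bs$, so
\begin{equation}\label{Eq:T}
|T|\leq(1+4r\eta)b\leq(1/r+\xi)n.
\end{equation}
Consider a remaining triple of type $1$. If $x'$ is not sent into $T$, then $x$ is eligible. If $x$ is not sent into $T$, then $x''$ is eligible. By \eqref{Eq:Extra}, the expected number of these vertices $x'$ and $x$ that are not sent into $T$ is at most $2\xi n$. By \eqref{Eq:TV}, any source is sent into $T$ with the same probability as the first vertex of its group, up to an error of $KL/n$. So the expected number of sources not sent into $T$ is at most $2L\xi n+KL$. The middle vertices $x$ are not sources. Hence the expected number of vertices sent into $T$ is at least
\[(1/r-\xi-2L\xi)n-KL+(c-2\xi)n.\]
Since the process is injective, this contradicts \eqref{Eq:T} when $\gamma$ is small and $n$ is large.
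\end{proof}

\section{Graphs with Many Cliques}\label{Sec:Many}

We first need a stability version of Theorem~\ref{Thm:HS}. Results of this kind are known (see, for example, \cite{Treglown}), but we include a short proof of the version that we use. Call an $n$-vertex graph \dfn{$(p,\zeta)$-diffuse} if every set of at least $(1/p-\zeta)n$ vertices contains at least $\zeta n^2$ nonadjacent pairs. This condition becomes weaker as $\zeta$ decreases, so we always assume that $0<\zeta\leq1/(2p)$.

\begin{lemma}\label{Lem:Almost}
Fix $p\geq3$ and $\zeta$, and put $\alpha=\zeta/(4p^3)$. If $Y$ is a $(p,\zeta)$-diffuse $n$-vertex graph with $\Delta(Y)\leq(1/p+\alpha)n$, then $Y$ has disjoint independent $p$-sets that cover all but $o(n)$ vertices.
\end{lemma}

\begin{proof}
We claim that for some $C=C(p,\zeta)$ and all large $n$, there is a random independent $p$-set $I$ that takes each value with probability at most $Cn^{-p}$ and contains each vertex with probability $p/n$. Multiplying the probabilities by $n/p$ and applying Theorem~\ref{Thm:Nibble} will then prove the lemma.

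The distributions obeying the bound $Cn^{-p}$ form a compact convex set. By the separation theorem, it suffices to find, for each $f\colon V(Y)\to\mathbb R$, such a distribution with $\EE\sum_{v\in I}f(v)\geq\frac pn\sum_vf(v)$. List the vertices in decreasing order of $f$, and let $V(s)$ be the set of the first $\lceil sn\rceil$ of them. By summation by parts, it is enough to arrange that
\begin{equation}\label{Eq:Dominate}
\EE|I\cap V(s)|\geq ps\qquad\text{for all }s\in\{1/n,2/n,\ldots,1\}.
\end{equation}

Put $\beta=1/p+\alpha$. We choose the elements $v_1,\ldots,v_p$ of $I$ in turn, calling a vertex admissible if it is distinct from and nonadjacent to those already chosen. Rule $0$ takes each $v_i$ to be a uniformly random admissible vertex of $V((i-1)\beta+\alpha)$; there are at least $\alpha n-p$ choices. For $1\leq j\leq p-1$, Rule $j$ does the same, except that $(v_j,v_{j+1})$ is a uniformly random nonadjacent pair of admissible vertices of $V(j\beta-\zeta)$. That set contains at least $(1/p-\zeta)n$ admissible vertices, so there are at least $\zeta n^2$ choices. Use each Rule $j\geq1$ with probability $\zeta/p$, and use Rule $0$ otherwise. The bound $Cn^{-p}$ holds for a suitable $C$.

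If $s<\alpha$, then the vertex $v_1$ under Rule $0$ contributes at least $s/(4\alpha)\geq ps$ to \eqref{Eq:Dominate}. If $s\geq(p-1)\beta+\alpha$, then $I\subseteq V(s)$ always. Otherwise, $(j-1)\beta+\alpha\leq s<j\beta+\alpha$ for some $1\leq j\leq p-1$, and every rule other than Rule $j$ puts at least $j$ vertices in $V(s)$. If $s<j\beta-\zeta$, then Rule $j$ puts at least $j-1$ vertices there, and $j-\zeta/p\geq ps$. If $s\geq j\beta-\zeta$, then Rule $j$ puts at least $j+1$ vertices there, and $j+\zeta/p\geq j+p^2\alpha\geq ps$. This proves \eqref{Eq:Dominate}.
\end{proof}

\begin{lemma}\label{Lem:Stable}
For all $p\geq3$ and $\zeta$, there is a $\gamma>0$ such that the following holds for all large multiples $n$ of $p$. If $Y$ is a $(p,\zeta)$-diffuse $n$-vertex graph with $\Delta(Y)\leq(1/p+\gamma)n$, then $V(Y)$ can be partitioned into independent $p$-sets.
\end{lemma}

\begin{proof}
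Let $X$ consist of $n/p$ disjoint copies of $K_p$; we must show that $X$ and $Y$ pack. Take $\gamma$ small. Choose $\lceil\gamma n\rceil$ of the copies and a center in each. Place these copies one at a time, each on a uniformly random independent $p$-tuple of distinct unused vertices.

At every stage, at least $(1/p-\zeta)n$ unused vertices lie outside any given $p-1$ neighborhoods. Fix $v$ and $Z$ as in Lemma~\ref{Lem:Absorb}(b), with $a=p-1$. We can build a suitable tuple by choosing the image of the center outside $N(Z)$, then $p-3$ more images outside $N(v)$, and finally a nonadjacent pair outside $N(v)$ and the neighborhoods of the $p-2$ earlier images. Thus each center succeeds with conditional probability at least $\zeta(2p)^{2-p}$. The Chernoff bound gives a $\delta$-absorbing partial packing for some $\delta>0$ independent of $n$. Since $\gamma$ is small, Lemma~\ref{Lem:Almost} applies to the graph induced on the unused vertices, with $\zeta/2$ in place of $\zeta$. It provides an extension with $o(n)$ unused vertices, so $X$ and $Y$ pack.
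\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Exact}]
The case $\Delta=1$ follows from the Sauer--Spencer theorem, so let $r=\Delta+1\geq3$. Write $n=rq+d$ with $-1\leq d\leq r-2$. The hypothesis on $Y$ says that $\Delta(Y)<q$. Suppose that there is a sequence of counterexamples with $n\to\infty$. Asymptotic notation refers to this sequence, and we pass to subsequences freely.

Every $K_r$ in $X$ is a connected component. Let $X'$ be the union of the other components. By Theorem~\ref{Thm:Brooks}, $X'$ has $o(n)$ vertices. We will obtain a contradiction by placing $X'$ and partitioning the rest of $V(Y)$ into independent $r$-sets.

\medskip\noindent\emph{Step 1: The structure of $Y$.}
Call a set (or rather a sequence of sets) of $q+o(n)$ vertices of $Y$ a \dfn{near-clique} if it contains $o(n^2)$ nonadjacent pairs. Let $s$ be the largest integer in $\{0,\ldots,r-1\}$ such that, along some subsequence, $Y$ has $s$ disjoint near-cliques $V_1,\ldots,V_s$. Pass to this subsequence, and let $V_0$ be the set of the other vertices. Put $p=r_0=r-s$ and $r_1=\cdots=r_s=1$, so that $|V_i|=r_iq+o(n)$ for every $i$. If $p\geq2$, then the maximality of $s$ implies that $Y\vert_{V_0}$ is $(p,\zeta)$-diffuse for some fixed $\zeta>0$ and all large $n$. This remains true, with a smaller $\zeta$, if we add or delete $o(n)$ vertices.

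Since $\Delta(Y)<q$, only $o(n^2)$ edges leave each near-clique. We can therefore declare $o(n)$ vertices \dfn{exceptional} in such a way that all other vertices, which we call \dfn{ordinary}, have uniformly $o(n)$ neighbors outside their own parts. Simultaneously move each exceptional vertex to a part in which it has the most neighbors. The properties above persist, and now every vertex has at most $q/2+o(n)$ neighbors in each part other than its own.

Call an independent set $I\subseteq V_i$ with $|I|\leq r_i+1$ a \dfn{seed} if $|N(I)\cap V_j|\leq q/2+o(n)$ for all $j\neq i$. The last condition holds whenever $I$ has at most one exceptional vertex. We can greedily enlarge a seed with ordinary vertices, avoiding any given set of $o(n)$ vertices, to an independent set with $\max\{|I|,r_i\}$ vertices in $V_i$ and any prescribed number of vertices up to $r_j$ in each other part $V_j$. Indeed, whenever we choose a vertex in a part $V_j$ (possibly with $j=i$), at most $(r_j-1/2)q+o(n)$ choices are excluded. Call an independent set \dfn{standard} if it has $r_i$ vertices in $V_i$ for every $i$.

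\medskip\noindent\emph{Step 2: Balancing the parts.}
Put $d_i=|V_i|-r_iq=o(n)$, so that $\sum_id_i=d$. Choose integers $d_i'$ with sum $d$ as follows. If $d\geq0$, require $0\leq d_i'\leq r_i$. If $d=-1$, put $d_i'=-1$ for one index $i$ with $d_i<0$, and put $d_j'=0$ for all other $j$. In both cases, $d_i>d_i'$ implies $d_i'\geq0$.

Suppose that $d_i>d_i'$. Then there are at least two parts, so $r_i+1\leq r$. Theorem~\ref{Thm:HS}, applied to $Y\vert_{V_i}$ with $q$ colors, gives $d_i$ disjoint independent sets of size $r_i+1$. Keep $d_i-d_i'$ of them. If every vertex of one of these sets has at most $q/(2r)$ neighbors outside $V_i$, then that set is a seed. Otherwise, retain just one of its vertices with more than $q/(2r)$ neighbors outside $V_i$, and greedily add $r_i$ new ordinary vertices of $V_i$ to form a seed. This is possible because at most $(r_i-1/(2r))q+o(n)$ choices are excluded each time.

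Extend all of these seeds to disjoint independent $r$-sets, which we call \dfn{transfers}. A transfer has $r_i+1$ vertices in the part $V_i$ that contains its seed, $r_j-1$ vertices in one part $V_j$ with $d_j<d_j'$, and the standard number in each other part. We use each such index $j$ exactly $d_j'-d_j$ times. Next, cover the remaining exceptional vertices by disjoint standard sets. If $h=o(n)$ sets have been chosen in total, then exactly $r_i(q-h)+d_i'$ vertices of $V_i$ remain, and all of them are ordinary.

\medskip\noindent\emph{Step 3: Placing $X'$.}
Write $|V(X')|=rk+d$. By Theorem~\ref{Thm:HS}, we can partition $V(X')$ into $r$ independent sets whose sizes differ by at most $1$. The choice of the $d_i'$ allows us to assign to each $V_i$ exactly $r_i$ of these sets, with total size $r_ik+d_i'$.

We first place the vertices assigned to $V_0$ on remaining vertices of $V_0$. This is trivial if $p=1$. If $p\geq2$, it is possible by Theorem~\ref{Thm:Embed}, since the complement of $Y$ has edge density at least $1-1/p-o(1)$ on these vertices. For $i\geq1$, the vertices assigned to $V_i$ are independent in $X$, and each of their placed neighbors excludes only $o(n)$ vertices of $V_i$. So we can place them greedily. Afterward, each $V_i$ has exactly $r_iq'$ vertices left, where $q'=q-h-k$. Let $V_i'$ be the set of these vertices.

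\medskip\noindent\emph{Step 4: Partitioning the rest.}
It suffices to partition $V_0'$ into independent $p$-sets. Indeed, we can then add the vertices of $V_1',\ldots,V_s'$ to these sets, one part at a time. Each time, we need a perfect matching in a bipartite graph with $q'$ vertices on each side and minimum degree $q'-o(n)$, and Hall's theorem provides one. The partition of $V_0'$ is trivial if $p=1$, and it comes from Lemma~\ref{Lem:Stable} if $p\geq3$.

We may therefore assume that $p=2$ and that the complement $G$ of $Y\vert_{V_0'}$ has no perfect matching. Take a maximum matching of $G$ and two uncovered vertices $v,v'$. All $G$-neighbors of $v$ and $v'$ are covered. Let $A$ and $B$ be the sets of matching partners of the $G$-neighbors of $v$ and of $v'$, respectively. Both sets have at least $q-o(n)$ vertices. An edge of $G$ with one end in $A$ and the other in $B$ would give an augmenting path, so any distinct $y\in A$ and $z\in B$ are adjacent in $Y$. If some $z$ lies in $A\cap B$, then $|A\cup B|\leq|N[z]|\leq q$, so $A\cap B$ is a clique of size $q-o(n)$. This is impossible for large $n$, as $Y\vert_{V_0}$ is diffuse. Hence $A$ and $B$ are disjoint sets of size $q+o(n)$ that are completely joined in $Y$. It follows that $Y\vert_A$ and $Y\vert_B$ have maximum degree $o(n)$.

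\medskip\noindent\emph{Step 5: Fixing the parity.}
Declare all $o(n)$ vertices of $V_0\setminus(A\cup B)$ exceptional, and attach each one to whichever of $A$ and $B$ contains fewer of its neighbors. This partitions $V_0$ into two \emph{sides} $A^+\supseteq A$ and $B^+\supseteq B$.

We now redo Steps 2 and 3 so that each \emph{piece} (a transfer, a standard set, or the image of $X'$) meets $V_0$ within a single side. An exceptional vertex of $V_0$ has at most $q/2+o(n)$ neighbors on its own side, so it can be extended there. A seed outside $V_0$ has at most $q/2+o(n)$ neighbors in $V_0$, so it can be extended on whichever side we like. For a transfer with three vertices in $V_0$, we can use an independent triple in $A$ or in $B$ as the seed. The portion of $X'$ assigned to $V_0$ can also be placed greedily in either $A$ or $B$.

It suffices to leave an even number of vertices in $A$. An even number will then be left in $B$, and each of these two remainders splits into nonadjacent pairs by Theorem~\ref{Thm:HS}. If some piece meets $V_0$ in an odd number of vertices, then it is a transfer or the image of $X'$, and we get the desired parity by choosing its side.

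Suppose that there is no such piece. Then $d_0=d_0'$, and this number is even. Since $d_0'\geq-1$, we conclude that $|V_0|$ is even and at least $2q$. If $|A^+|$ and $|B^+|$ are even, we are done. If both are odd, assume without loss of generality that $|B^+|\geq q$. Because $\Delta(Y)<q$, any $y\in A$ has a non-neighbor $z\in B^+$. The pair $\{y,z\}$ is a seed. The seeds of the transfers all lie outside $V_0$, so we can choose them first, extend $\{y,z\}$ to one additional standard set, and then continue as before. This corrects the parity and completes the proof.
\end{proof}

\section{Concluding Remarks and Open Problems}\label{Sec:Conclusion}

\subsection{The remaining cases}
We have not proved Conjecture~\ref{Conj} in full. Our theorems say nothing about small graphs, and they do not give the exact bound when both degrees are unbounded. They do show that in any sequence of counterexamples with $n\to\infty$, both maximum degrees tend to infinity and $\Delta(X)\Delta(Y)=(1-o(1))n$. In this range, the complements of the sets $N(W)$ and $N(Z)$ in Lemma~\ref{Lem:Absorb}(a) can have sublinear size, so a different absorber seems to be needed.

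\subsection{Sparse pairs for which $\FS(X,Y)$ is connected}
Corollary~\ref{Cor:Asymptotic} is sharp for isolated vertices, but the graphs in Example~\ref{Exam:Sharp} are themselves disconnected. How small can $\Delta(X)\Delta(Y)/n$ be if $\FS(X,Y)$ is connected and both degrees tend to infinity? It would also be interesting to determine the best value of $\gamma$ in Theorem~\ref{Thm:Brooks} when $X$ is connected.

\subsection{Algorithms}
The weights in Proposition~\ref{Prop:Hall} come from Brouwer's theorem, which does not supply an efficient way to find them. Can the packings in Theorems~\ref{Thm:Exact} and~\ref{Thm:Large} be constructed in polynomial time?

\end{document}
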